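\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\gotha}{\mathfrak{a}}
\newcommand{\Far}{\mathfrak{F}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Attenuation of plurisubharmonic singularities in arbitrary dimension}
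\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a plurisubharmonic function on a germ of a complex analytic variety and a
number $\epsilon>0$, we construct a smooth projective modification on which the
associated current is the sum of a normal crossings divisor and a current with
Lelong numbers less than $\epsilon$. This extends a theorem of Favre and Jonsson
from the plane to arbitrary dimension, and answers the local form of a question
of Favre, Guedj, and Jonsson. The proof combines a study of large clusters of
roots of Weierstrass polynomials with an economical resolution of abelian
quotient singularities.
\end{abstract}

\section*{Introduction}

By Hironaka's theorem, the current of integration along a hypersurface becomes
a normal crossings divisor on a suitable modification. This fails for a general
closed positive $(1,1)$-current, which may have positive Lelong numbers at a
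dense set of points on every modification. One can only hope to \emph{attenuate}
its singularities, that is, to make its Lelong numbers uniformly small after
removing a normal crossings divisor.

In dimension two this is possible. After a first result of Mimouni (see
\cite{bm}), it was proved for germs by Favre and Jonsson \cite[Theorem~7.1]{fj},
using the valuative tree, and for compact surfaces by Guedj \cite{guedj}. The
case of dimension at least three is recorded in \cite[Question~34]{dgz} as a
question of Favre, Guedj, and Jonsson. Demailly's approximation theorem
\cite{demailly} and the valuative theory of \cite{bfj} are available in all
dimensions. However, on a log resolution of the $m$-th multiplier ideal, they
only bound the remaining Lelong numbers by $1/m$ times a log discrepancy, and
that discrepancy may grow much faster than $m$.

In this paper we solve the local problem in every dimension, for arbitrary
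plurisubharmonic (psh) functions on possibly singular germs
(Theorem~\ref{T:main}). We describe the three parts of the argument, and then
indicate what is left open.

\subsection{Birational geometry}

In \S\ref{sec:prelim} we restate the problem for totally bounded families of
functions on valuations. Families are needed for the induction on dimension;
their total boundedness will also compensate for the absence of any notion of
degree on a germ. In \S\ref{sec:toric} we resolve certain abelian quotient
singularities of order $\mu$ using only divisors of log discrepancy
$\mu^{o(1)}$. A polynomial bound for simplicial cones is due to von Thaden
\cite{vt}, but we need an arbitrarily small exponent. Our use of closed
subgroups of a real torus follows Lawrence \cite{lawrence} and Borisov
\cite{borisov}.

\subsection{Clusters of roots}

As in Jung's method and in \cite{adj}, we fibre the germ in curves. As in
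\cite{kedlaya, temkin}, we study the fibres through nonarchimedean discs lying
over valuations of the base. Only discs containing a definite proportion of the
roots of a polynomial matter here. In \S\ref{sec:discs} we prove an approximate
Abhyankar--Jung theorem for them: once certain resultants have been attenuated
on the base, these discs have centers given by fractional power series.

\subsection{Construction of the modification}

In \S\ref{sec:farey} we blow up these centers, in an order dictated by the Farey
dissection. For a small parameter $\kappa$, this produces an orbifold on which
the remaining multiplicities are $O(\sqrt\kappa)$ and the local groups have
order polynomial in $1/\kappa$. The resolution of \S\ref{sec:toric} therefore
keeps the multiplicities small. The induction is completed in \S\ref{sec:main}.

\subsection{Further remarks}

Our modification is projective, but we do not claim that it is a composition of
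blowups with smooth centers. It depends on a choice of projections, so the local
constructions need not glue. In particular, we do not settle the global form of
\cite[Question~34]{dgz} on an arbitrary compact complex manifold.

\section{Preliminaries on valuations}\label{sec:prelim}

We first formulate the statement to be proved by induction.

\subsection{Ideal functions}

\begin{notation}
Put $\calO_n=\CC\{z_1,\dots,z_n\}$. We identify a projective $\calO_n$-scheme
with the germ of the associated complex space along the fibre over $0$.
Divisorial valuations over $\Spec\calO_n$ may have any center. We write $A(v)$
for the log discrepancy, and $A_Y(v)$ for the log discrepancy relative to $Y$.
Recall that if $Y$ is smooth and the center of $v$ passes through $z$, then
\begin{equation}\label{eq:skoda}
v(\gotha)\le A_Y(v)\ord_z(\gotha)
\end{equation}
for every ideal $\gotha$.
\end{notation}

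\begin{defn}
An \emph{ideal function} is a function $\phi(v)=v(\gotha)/N$ of a valuation $v$,
where $\gotha\subseteq\calO_n$ is a nonzero ideal and $N$ is a positive integer.
Ideal functions are stable under minima and nonnegative rational linear
combinations. We use the norm $\|\phi\|=\sup_v|\phi(v)|/A(v)$, with $v$ running
over divisorial valuations.

A \emph{model} $(Y,D)$ consists of a projective birational morphism
$Y\to\Spec\calO_n$ with $Y$ regular, and a simple normal crossings divisor $D$
containing the exceptional locus. For a closed point $z\in Y$, put
\[
\res_z\phi=\phi(\ord_z)-\sum_{E\ni z}\phi(\ord_E)\ge0,
\]
where $E$ runs over components of $D$. Let $(P_n)$ be the following assertion.
\begin{quote}
For every totally bounded set $\calC$ of ideal functions on $\calO_n$ and every
$\epsilon>0$, there is a model with $\res_z\phi\le\epsilon$ for all $z$ and all
$\phi\in\calC$.
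\end{quote}
\end{defn}

\subsection{Heights}

Attenuating minima forces the members of a family to be locally almost
proportional.

\begin{lemma}\label{L:heights}
Assume $(P_n)$. Let $\calC_0\subseteq\calC$ be nonempty totally bounded sets of
ideal functions, such that each member of $\calC$ is bounded above by a member
of $\calC_0$. For any $\delta>0$ there are a model $(Y,D)$ and numbers $h_E>0$,
indexed by the components of $D$, with the following properties at each closed
point $z$.
\begin{enumerate}
\item[(a)] For $\phi\in\calC$, we have $\res_z\phi\le\delta$ and
$\phi(\ord_E)\le h_E$.
\item[(b)] For $\phi\in\calC$, there is $\lambda\in[0,1]$ with
$|\phi(\ord_E)-\lambda h_E|\le9\delta$ for all $E\ni z$. For some
$\phi\in\calC_0$ one may take $\lambda=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply $(P_n)$ to the functions $\min(\lambda\xi,\phi)$ with $\xi,\phi\in\calC$
and $\lambda\in\QQ\cap[0,1]$. Put $h_E=\delta+\sup_\phi\phi(\ord_E)$. Given $z$,
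choose $\xi\in\calC_0$ such that $u=(\xi(\ord_E))_{E\ni z}$ has coordinate sum
$|u|$ within $\delta$ of the supremum over $\calC$. Let $u'$ be the analogous
vector for $\phi$, and choose $\lambda$ with $|\lambda|u|-|u'||\le2\delta$. Then
\[
\min(\lambda|u|,|u'|)-\sum_E\min(\lambda u_E,u'_E)\le\delta,
\]
so $\sum_E|\lambda u_E-u'_E|\le4\delta$. This also gives
$u_E\le h_E\le u_E+5\delta$, and (b) follows.
\end{proof}

\section{Economical resolution}\label{sec:toric}

We use the standard dictionary between fans and toric varieties \cite{kkms}.

\subsection{Thin subdivisions}

\begin{defn}
Let $\sigma$ be a simplicial cone with primitive generators $v_i$. Its
\emph{multiplicity} is the index of $\bigoplus\ZZ v_i$ in its lattice. Given
vectors $p_j\in\sigma$ and weights $c_j>0$, let $\Sigma(p,c)$ be the normal fan
of
\[
\{m: m(v_i)\ge0,\ m(p_j)\ge c_j\}.
\]
It subdivides $\sigma$. Each maximal cone is spanned by the vectors whose
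constraints are equalities at some vertex; we call such a set of vectors
\emph{tight}. For generic $c$, tight sets are linearly independent.
\end{defn}

\begin{lemma}\label{L:thin}
Given $n$ and $M\ge1$, there exist $\mu_0,B_0$ with the following property. Let
$k\le n$, and let $L\supset\ZZ^k$ be a lattice of index greater than $\mu_0$.
Then there exist $B\in[2,B_0]$, a nonzero face $\tau$ of the orthant, vectors
$p_j\in L$ in the relative interior of $\tau$ with coordinate sums at most
$B-1$, and a nonempty open set of weights $c$, such that any $k$ vectors in a
tight set have determinant at most $B^{-M}$ in absolute value. Here the $v_i$
are taken to be the standard basis vectors.
\end{lemma}
\begin{proof}
It suffices to show that any sequence of lattices $L_i$ with index tending to
infinity has a subsequence for which a single $B$ works. We may assume that
$L_i/\ZZ^k$ converges in the Hausdorff metric to a closed subgroup $G$ of
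$\RR^k/\ZZ^k$. The $L_i$ contain nonzero vectors tending to $0$, so the Lie
algebra $V$ of $G$ is a nonzero rational subspace. Choose $w\in V\cap\ZZ^k$ with
maximal support, and let $\tau$ be the corresponding face.

A coordinate $x$ outside this support vanishes on $V$, so some positive multiple
$ex$ vanishes on $G$. Then $ex(L_i)$ is a subgroup of $\RR/\ZZ$ close to $0$,
hence is trivial for large $i$. It follows that each point of $\ZZ^k+V$ in the
relative interior of $\tau$ is a limit of points of $L_i\cap\tau$.

Write $w=w^+-w^-$ with $w^\pm\ge0$ of disjoint supports and $w^+\neq0$. Put
$B=2+\sum|w_l|$ and fix an integer $J\ge2B^{M+2}$. If $w^-=0$, take the single
vector $p_1=w/J$, with $c_1=1$. Otherwise, for $0<j<J$ put
\[
t_j=j/J,\qquad p_j=(1-t_j)w^-+t_jw^+,\qquad c_j=1+t_j(1-t_j).
\]
A basis inside a tight set contains one or two of the $p_j$. If it contains two,
they are consecutive, because $c_j$ is strictly concave in $j$; the determinant
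is then $\pm w_lw_{l'}/J$ for some $l,l'$. If it contains one, the vertex $m$ has
a single nonzero coordinate $l$. As $c_j/t_j$ decreases and $c_j/(1-t_j)$
increases, we have $j=1$ if $w_l>0$, and $j=J-1$ if $w_l<0$. The determinant is
then $\pm w_l/J$, as it is when $w^-=0$.

Thus all determinants are at most $B^{-M}/2$. Now replace the $p_j$ by nearby
points of $L_i\cap\tau$, and $c$ by nearby weights. A tight basis for the
perturbed data is close either to a dependent set or to a tight basis for the
original data. This gives the required bound.
\end{proof}

\subsection{Almost toroidal pairs}

\begin{defn}
Let $Y$ be a normal complex space, considered near a compact analytic subset,
and let $D$ be a reduced divisor. The pair is \emph{almost toroidal} if each
point has a chart $U_\sigma\times\CC^r$, with $\sigma$ simplicial, in which the
components of $D$ through the point correspond bijectively to all the rays of
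$\sigma$, or to all but one. The remaining ray is called \emph{free}. If its
lattice splits off as a direct summand, we absorb it into $\CC^r$ and do not
count it. The \emph{multiplicity} $\mu(z)$ of the point $z$ is that of $\sigma$.
Each chart has a canonical smooth finite cover which is \'etale in codimension
one.
\end{defn}

\begin{prop}\label{P:resolve}
Given $n$ and $M\ge1$, there is a constant $C$ with the following property. If
$(Y_0,D_0)$ is almost toroidal of dimension $n$ with multiplicities at most
$\mu$, there is a projective modification $Y\to Y_0$ such that $Y$ is smooth,
the preimage of $D_0$ has simple normal crossings and contains the exceptional
locus, and each component $E$ of this preimage satisfies
$A_{Y_0}(\ord_E)\le C\mu^{1/M}$.
\end{prop}
\begin{proof}
We first explain how to globalize a subdivision. Let $\tau$ be a face of the
cone at some point, such that the free ray, if it belongs to $\tau$, does not
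split off from $\tau$. Let $p_j$ be lattice vectors in the relative interior of
$\tau$, whose coefficients on the free ray, if present, lie in $(0,1]$.

The face determines an irreducible closed subset $Z$, which is an orbit closure
in every chart. Indeed, the nonfree rays of $\tau$ determine a component $Z_0$
of an intersection of boundary divisors. Either $Z=Z_0$, or $Z$ is a divisor in
$Z_0$, lying in no further boundary component, along which the multiplicity
jumps.

The $p_j$ define monomial valuations along $Z$, independently of the chart. To
see this, note that on the smooth cover the boundary coordinates are unique up
to units. If $u,u'$ are two choices of the free coordinate, expand $u'$ in the
first chart. A monomial not divisible by $u$ has positive weight, congruent to
$p_j(u)$ modulo $\ZZ$, and hence at least $p_j(u)$. The same holds with $u,u'$
exchanged. So for rational $c$ and sufficiently divisible $e$, the conditions
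$p_j(f)\ge ec_j$ define a coherent ideal. Its normalized blowup is given by
$\Sigma(p,c)$ in each chart along $Z$, and is almost toroidal for generic $c$.

At each stage, let $a(z)$ be the maximum of $1$ and the numbers
$A_{Y_0}(\ord_E)$ for boundary components $E\ni z$. The function $A_{Y_0}$ is
linear on each cone and equals $1$ on the generator of a free ray.

Suppose that $\mu(z)>\mu_0$ at some point. If there is no free ray at $z$, use
Lemma~\ref{L:thin} directly. If there is a free ray $\rho$, apply the lemma to
the quotient by $\rho$, obtaining a face $\tau_0$. If $\rho$ splits off from
$\tau_0+\rho$, lift the vectors to $\tau_0$. Otherwise lift them to
$\tau_0+\rho$, with $\rho$-coefficients in $(0,1]$. In either case, the new cones
containing $\rho$ project to the cones supplied by the lemma. Hence each point
$z'$ over a point $z\in Z$ satisfies one of the following.
\begin{enumerate}
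\item[(i)] We have $\mu(z')\le B^{-M}\mu(z)$ and $a(z')\le Ba(z)$.
\item[(ii)] There is a free ray at $z$ but not at $z'$, and
$\mu(z')\le B_0^n\mu(z)$, $a(z')\le B_0a(z)$.
\end{enumerate}
No free ray is ever created. Among points with $\mu>\mu_0$, consider the closed
locus where the pair (number of free rays, $\mu$) is lexicographically maximal,
and always choose $z$ general in one of its components. The process then
terminates. Along any chain of points, (ii) occurs at most once, so at the end
$a^M\le B_0^{M+n}\mu$.

To finish, repeatedly take a cone of maximal multiplicity and subdivide at one
nonzero lattice vector with all coefficients in $[0,1)$. Each affected point has
its multiplicity lowered, and $a$ multiplied by at most $n$. This costs a factor
of at most $n^{\mu_0}$.
\end{proof}

\section{Heavy discs}\label{sec:discs}

We now study the roots of polynomials over a model of the base.

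\subsection{Setup}

Fix $n\ge2$, a model $(Y',D')$ of $\Spec\calO_{n-1}$, and numbers $h_E>0$ for
the components of $D'$. Let $F$ be a finite set of Weierstrass polynomials
$f\in\calO_{n-1}[y]$, each equipped with an integer $N_f\ge\max(1,\deg f)$.

\begin{defn}
A \emph{base chart} is the completed local ring of $Y'$ at a closed point, or
the completed strict henselization of such a ring at a prime of height two.
Write it as $\Bbbk[[x_1,\dots,x_m]]$, where $x_1,\dots,x_k$ define the components
$E_1,\dots,E_k$ of $D'$. Put $h_l=h_{E_l}$ for $l\le k$ and $h_l=0$ for $l>k$.
For a sufficiently divisible integer $q$, let $R$ (resp.\ $R'$) be obtained by
adjoining $q$-th roots of $x_1,\dots,x_k$ (resp.\ of all the $x_l$). Let $\Omega$
be an algebraic closure of the fraction field of $R'$.

A \emph{weight} $b\in\RR_{\ge0}^m$ defines a monomial valuation; when we
evaluate it on $\Omega$, an extension is understood. Write $|b|=\sum b_l$ and
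$h(b)=\sum h_lb_l$, and let $e_l$ be the standard basis.
\end{defn}

\begin{defn}
The disc $\DD_b(\alpha,r)=\{\beta\in\Omega: b(\alpha-\beta)\ge r\}$ has
\emph{depth} $r$. Its \emph{$f$-mass} is $1/N_f$ times the number of roots of
$f$ in it. Roots are always counted with multiplicity. Put
\begin{align*}
g_f(\alpha;b,r)&=\frac1{N_f}\sum_{f(\beta)=0}\min(b(\alpha-\beta),r),\\
\Psi_{f,f'}(b;r,\zeta)&=\frac1{N_{f'}}\sum_{f'(\alpha)=0}
\min(g_f(\alpha;b,r),\zeta).
\end{align*}
The first expression depends only on the disc. It is concave in $r$, and its
left derivative is the mass. The second is independent of the extension of $b$.
If $\alpha\in R'[1/x_1\cdots x_m]$, then $N_fg_f$ is the monomial valuation of
$f$ with weight $r$ on $y-\alpha$. In that case $g_f$ is homogeneous and
superadditive in $(b,r)$.
\end{defn}

\begin{hypothesis}\label{H:level}
Throughout \S\ref{sec:discs}, fix $S\ge1$ and assume that in every base chart,
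for all $f,f'\in F$,
\[
\Psi_{f,f'}(b;r,\zeta)=\Psi_{f,f'}(b';r,\zeta)+O(\delta(|b|+|b'|))
\]
whenever $h(b)=h(b')$ and $r\le Sh(b)$. The implied constant depends only on $n$
and $S$.
\end{hypothesis}

We take $\delta$ small after all other constants have been fixed. The symbol
$o(1)$ denotes a quantity bounded by a function of $\delta$ which tends to $0$.
This function may depend on the fixed constants, but not on $Y'$, $h$, $F$, or
the chart. The letter $\kappa_0$ denotes a fixed positive constant, and a disc
is \emph{heavy} if its mass is bounded below by such a constant.

\subsection{Moving discs}

\begin{defn}
A \emph{level path} is a continuous family $(b_\tau)_{\tau\in[0,1]}$ of
valuations on a finite Galois extension of the fraction field of $R'$ splitting
$F$, which restricts to weights with $|b_\tau|$ bounded and $h(b_\tau)$ constant.
Any such path of weights lifts to a level path with prescribed starting point,
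since paths lift along quotients by finite groups \cite[Theorem~II.6.2]{bredon}.

A \emph{moving disc} is a family of discs of a fixed depth $r\le Sh(b_\tau)$,
such that $[0,1]$ is a finite union of closed intervals on each of which the
center can be taken constant. It is \emph{heavy} if its members are heavy for
one fixed polynomial in $F$.
\end{defn}

\begin{lemma}\label{L:rigid}
Along a level path, the following hold.
\begin{enumerate}
\item[(a)] The value of any $g_f$ on a heavy moving disc varies by $o(1)$.
\item[(b)] For two heavy moving discs of depth $r$ with centers
$\alpha,\alpha'$, the quantity $\min(r,b_\tau(\alpha-\alpha'))$ varies by $o(1)$.
\item[(c)] A disc at $b_0$ of depth $r\le Sh(b_0)$ and $f$-mass at least
$\kappa_0$ is contained in the initial member of a moving disc of depth
$r-o(1)$ and $f$-mass at least $\kappa_0/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that concave functions $\psi_\tau$, with slopes in $[0,1]$, lie within
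$\delta'$ of $\psi_0$. If the slope of $\psi_\tau$ jumps by at least $\theta$ at
$x$, then comparing second differences shows that the slope of $\psi_0$ drops by
at least $\theta/2$ within distance $8\delta'/\theta$ of $x$. So all such points
$x$, for all $\tau$, lie in at most $2/\theta$ intervals of length
$32\delta'/\theta$.

In (a), the value in question is continuous in $\tau$ and is such a point for
$\zeta\mapsto\Psi_{f,f'}(b_\tau;r,\zeta)$. In (b), the quantity is continuous,
and either equals $r$ or is such a point for
$r'\mapsto\Psi_{f,f'}(b_\tau;\min(r',r),r)$. This proves (a) and (b).

For (c), fix $\eta>0$ and put $\theta=\kappa_0^2/32$. The left derivative of
$r'\mapsto\Psi_{f,f}(b_\tau;r',r)$ is $N_f^{-2}$ times the number of pairs of
roots with $b_\tau(\alpha-\beta)\ge r'$. By the pigeonhole principle, for a fixed
$w>0$ there is an interval $[r'-2w,r'+2w]\subseteq[r-\eta,r]$ across which this
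slope drops by at most $\theta$ when $\tau=0$. For small $\delta$ and every
$\tau$, at most $2\theta N_f^2$ pairs then have
$b_\tau(\alpha-\beta)\in[r'-w,r'+w]$.

Consider a disc $\DD$ of depth $r'$ and mass at least $\kappa_0/2$. Let $\mu^-$
be the mass of the disc of depth $r'-w$ containing it, and $\mu^+$ the largest
mass of a disc $\DD^+\subseteq\DD$ of depth $r'+w$. Counting pairs gives
$\mu^--\mu^+\le\kappa_0/8$. Suppose $\mu^-\ge3\kappa_0/4$, as is the case
initially. Recenter $\DD$ at a root in $\DD^+$. By uniform continuity, it
retains the roots of $\DD^+$, and hence has mass at least $\kappa_0/2$, over a
further interval of $\tau$ whose length is bounded below. Now apply (a) at the
depths $r'$ and $r'-w$ to the entire path traversed so far. We get
$w\mu^-\ge w\kappa_0-o(1)$ at its endpoint, so the process continues up to
$\tau=1$. Since $\eta$ was arbitrary, (c) follows.
\end{proof}

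\subsection{Fixed centers}

\begin{lemma}\label{L:linear}
Let $\alpha\in R'[1/x_1\cdots x_m]$, $s\le S$, and $\lambda\ge0$. Let
$b_1,\dots,b_p$, with $p\le n$, be weights with $|b_l|\le1$ and
$h(b_l)\le h(b_1)\ne0$. Suppose that each $\DD_{b_l}(\alpha,sh(b_l)-\lambda)$ has
$f'$-mass at least $\kappa_0$. Put
$\Phi_f(t)=g_f(\alpha;b_1,th(b_1))/h(b_1)$, and let $b=\sum c_lb_l$ with
$c_l\in[0,1]$.
\begin{enumerate}
\item[(a)] For $f\in F$ and $t\le s$, we have
$g_f(\alpha;b,th(b))=h(b)\Phi_f(t)+O(\lambda)+o(1)$.
\item[(b)] There is $C_1=C_1(n,\kappa_0)\ge1$ such that the following holds for
$c$ bounded away from $0$ and $\lambda\le c/C_1$. If $c_j=1$ and
$\DD_{b_j}(\alpha,sh(b_j)+c)$ has $f'$-mass at least $\kappa_0$, then
$\DD_b(\alpha,sh(b)+\kappa_0c/4)$ has $f'$-mass at least $\kappa_0/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a given $t\le s$, write $G_f(a)=g_f(\alpha;a,th(a))$. We first prove a claim.
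Let $a,a'$ be bounded weights with $h(a')=\rho h(a)$, $h(a)>0$, and $\rho\le n$.
Fix $c>0$. Suppose that $\DD_a(\alpha,th(a)+c)$ has $f'$-mass at least
$\kappa_0$, and that $G_{f'}(a')\ge\rho G_{f'}(a)-\kappa_0c/4$. Then
\begin{equation}\label{eq:claim}
G_f(a')\le\rho G_f(a)+o(1)\qquad(f\in F).
\end{equation}
Indeed, put $a_\tau=a+\tau a'$ and
$d_f(\tau)=G_f(a_\tau)-(1+\tau\rho)G_f(a)$. By superadditivity,
\[
g_{f'}(\alpha;a_\tau,th(a_\tau)+c)\ge G_{f'}(a_\tau)-d_{f'}(\tau)+3\kappa_0c/4.
\]
As long as $d_{f'}\le\kappa_0c/4$, the disc
$\DD_{a_\tau}(\alpha,th(a_\tau))$ thus has mass at least $\kappa_0/2$. Rescaling
to a level path, Lemma~\ref{L:rigid}(a) gives $d_f=o(1)$ on that range. By
continuity the range is all of $[0,1]$. Since $G_f(a')\le G_f(a+a')-G_f(a)$, we
obtain \eqref{eq:claim}.

We now prove (a), for which we may assume that the given $t$ equals $s$.
First let $b=b_l$. If $h(b_l)=0$, the given disc contains a root and so contains
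all roots of $F$; hence $g_f(\alpha;b_l,0)=O(\lambda)$. Otherwise apply the claim
at the time $s-(\lambda+c)/h(b_l)$ to the weights $b_l$ and
$(h(b_l)/h(b_1))b_1$, taking for $a$ the one with smaller $G_{f'}$. The
conclusion for $f'$ allows us to exchange their roles. So each $G_f$ takes the
same value on both, up to $o(1)$. As $g_f$ is $1$-Lipschitz in the depth, (a)
holds for $b_l$ with error $O(\lambda+c)+o(1)$.

For general $b$, superadditivity gives the lower bound. For the upper bound,
apply the claim to $a=b_1$ and $a'=b$, with $c$ replaced by a large multiple
$c'$ of $\lambda+c$, at the time $s-(\lambda+c')/h(b_1)$. Letting $c$ tend to $0$
slowly with $\delta$ proves (a).

In (b), superadditivity and (a) show that $g_{f'}(\alpha;b,\cdot)$ increases by
at least $\kappa_0c/2$ between $sh(b)$ and $sh(b)+c$. Its slopes are at most $1$,
so the assertion follows by concavity.
\end{proof}

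\begin{defn}
We call $\alpha\in R'$ a \emph{$\kappa_0$-center up to time $s\le S$} if, for some
$f'\in F$, every disc $\DD_{e_l}(\alpha,sh_l-o(1))$ has $f'$-mass at least
$\kappa_0$. By Lemma~\ref{L:linear}(a), there are then functions $\Phi_f$ with
\begin{equation}\label{eq:linear}
g_f(\alpha;b,th(b))=h(b)\Phi_f(t)+o(1)|b|\qquad(t\le s)
\end{equation}
for all weights $b$. Taking differences for $f=f'$ shows that
$\DD_b(\alpha,sh(b)-o(1)|b|)$ is heavy for all $b$.
\end{defn}

\begin{lemma}\label{L:wall}
If $\alpha,\alpha'$ are centers up to time $s$, then one of the following holds.
\begin{enumerate}
\item[(a)] We have $e_l(\alpha-\alpha')\ge sh_l-o(1)$ for all $l$.
\item[(b)] The element $\alpha-\alpha'$ is $x^\gamma$ times a unit, where
$\gamma_l=th_l+o(1)$ for some $t\le s$ and all $l$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $h\neq0$. Put $b=\sum e_l$ and
$t=\min(s,b(\alpha-\alpha')/h(b))$. Applying Lemma~\ref{L:rigid}(b) to the
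segment from $(h_l/h(b))b$ to $e_l$ gives $e_l(\alpha-\alpha')\ge th_l-o(1)$. If
$t=s$, this is (a). Otherwise $b(\alpha-\alpha')-\sum_le_l(\alpha-\alpha')$ is
$o(1)$ and lies in $q^{-1}\ZZ$, so it vanishes. This gives (b).
\end{proof}

\subsection{Existence of centers}

The rest of this section is devoted to the following result.

\begin{prop}\label{P:centers}
Let $b$ be a weight with $|b|=1$ and $h(b)>0$. Let $\DD$ be a disc at $b$ of depth
$sh(b)$, with $0\le s\le S$, and of $f'$-mass at least $\kappa_0$. If $q$ is
sufficiently divisible in terms of $\kappa_0$, there is a $\kappa_0/4$-center
$\alpha\in R$ for $f'$ up to time $s-o(1)/h(b)$, such that
$b(\alpha-\beta)\ge sh(b)-o(1)$ for $\beta\in\DD$.
\end{prop}

Order the variables so that $h_1\ge h_2\ge\cdots$. In any given chart, it is
enough to treat $b=e_1$ and to produce a $\kappa_0/2$-center. Indeed, we may then
move $\DD$ along the segment from $b$ to $(h(b)/h_1)e_1$ by
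Lemma~\ref{L:rigid}(c), choose a center there, and compare it with the moving
disc by Lemma~\ref{L:rigid}(b). We begin with $m=2$.

\begin{lemma}\label{L:correct}
Let $m=2$, $\{j,l\}=\{1,2\}$, and $h_j>0$. Put $\sigma=\min(1,h_j/h_l)$ and fix
$c>0$. Let $\alpha,\alpha'\in R'[1/x_1x_2]$ differ by $x_j^{th_j}x_l^\gamma$ times
a unit, with $t\le S$. Suppose that $\DD_{e_j}(\alpha',th_j+c)$ and
$\DD_{\sigma e_l}(\alpha,\sigma th_l-\lambda)$ have $f'$-mass at least $\kappa_0$.
If $\lambda/c$ is sufficiently small, then
$\sigma(th_l-\gamma)\le4C_1\lambda+o(1)$.
\end{lemma}
\begin{proof}
Fix a small $c_0>0$, put $\lambda_1=4(C_1\lambda+c_0)$, and suppose
$\sigma(th_l-\gamma)\ge\lambda_1$. Choose $b'=\tau\sigma e_l$, with $0<\tau\le1$,
such that $b'(\alpha'-\alpha)=th(b')-\lambda_1$. Note that $h(b')\le h_j$.

By Lemma~\ref{L:linear}(b), the discs $\DD_b(\alpha',th(b))$ are heavy along the
segment from $e_j$ to $e_j+b'$. By the same lemma, so are the discs
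$\DD_b(\alpha,t'h(b))$, where $t'=t-\lambda_1/(4h_j)$. At $e_j$, the two discs of
depth $t'h_j$ coincide. Lemma~\ref{L:rigid}(b) therefore gives
\[
(e_j+b')(\alpha'-\alpha)\ge th(e_j+b')-\lambda_1/2-o(1),
\]
whereas the left side equals $th(e_j+b')-\lambda_1$.
\end{proof}

\begin{lemma}\label{L:two}
Proposition~\ref{P:centers} holds when $m=2$.
\end{lemma}
\begin{proof}
Take $b=e_1$ and put $\DD_1=\DD$. Fix a small $\eta<1/q$, then a much smaller
$\lambda>0$, and put $c'=\kappa_0\lambda/16$. If $h_2>0$, move $\DD_1$ along the
segment from $b_1=(h_2/h_1)e_1$ to $e_2$. This yields a disc $\DD_2$ of depth
$sh_2-o(1)$ and mass at least $\kappa_0/2$. If $h_2=0$, ignore $\DD_2$ below.

For $\alpha\in R'$, let $r_j$ be the depth of the smallest disc at $e_j$
containing $\DD_j$ and $\alpha$. The disc $\DD_j$ has at most $2/\kappa_0$
conjugates over $\Bbbk((x_l))((x_j))$, so by Puiseux's theorem it has a center in
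$\Bbbk((x_l^{1/q}))[x_j^{1/q}]$. Thus if $\alpha\notin\DD_j$, then
$r_j\in q^{-1}\ZZ$, and we can increase $r_j$ by replacing $\alpha$ with
\[
\alpha'=\alpha+x_j^{r_j}x_l^\gamma\cdot(\text{unit}).
\]
We call this a \emph{correction} at $e_j$. A priori $\gamma$ may be negative.

Starting from $(0,0)$, we construct pairs $(\alpha,a)\in R'\times q^{-1}\ZZ$ such
that, with $t=r_1/h_1$,
\[
r_2\ge\min(a,\operatorname{depth}\DD_2),\qquad th_2\ge a-1/q+c'/2.
\]

Suppose that $th_2<a+\lambda$ and $r_1\le sh_1-\eta$. Make a correction at $e_1$.
Lemma~\ref{L:correct} gives $\gamma\ge th_2-O(\max(0,th_2-a))-o(1)>a-1/q$. So
$\gamma\ge a$, and we pass to $(\alpha',a)$.

Suppose that $th_2\ge a+\lambda$. Then $\DD_2$ has depth at least $a+\lambda/2$.
If $r_2>a$, pass to $(\alpha,a+1/q)$. If $r_2=a$, make a correction at $e_2$. By
Lemma~\ref{L:correct}, $b_1(\alpha'-\alpha)\ge a-o(1)$. Apply
Lemma~\ref{L:linear}(b) at the time $a/h_2$, and rescale. The discs of depth
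$a+c'/2$ about $\alpha'$ are then heavy from $e_2$ to the midpoint of the
segment, and those about $\alpha$ are heavy from $b_1$ to the midpoint. Each
family contains our moving disc at its endpoint. By Lemma~\ref{L:rigid}(b),
\[
\tfrac12(b_1+e_2)(\alpha'-\alpha)\ge a+c'/2-o(1).
\]
That is, $\gamma h_2/h_1\ge a+c'-o(1)$. Hence $\alpha'\in R'$, and we pass to
$(\alpha',a+1/q)$.

The number $a$ increases only finitely often, and in between $r_1$ increases
discretely. So we reach a pair with $th_2<a+\lambda$ and $r_1>sh_1-\eta$. The disc
$\DD_{e_2}(\alpha,sh_2-\eta-\lambda)$ then has mass at least $\kappa_0/2$. As
$\eta$ was arbitrary, we have the desired center in $R'$.

If $x_2$ is not a boundary variable, the difference between $\alpha$ and a
conjugate over $R$ is divisible by $x_2^{1/q}$, and so falls under
Lemma~\ref{L:wall}(a). We replace $\alpha$ by the average of these conjugates.
\end{proof}

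\begin{proof}[Proof of Proposition~\ref{P:centers}]
We may work at a closed point. We first show that a heavy disc at $e_j$, of depth
$r\le Sh_j$, has a center in $R$ after its depth is lowered by $o(1)$. Fix
$\eta>0$, and suppose that $\alpha\in R$ meets the disc at depth $a<r-\eta$.
Counting conjugates gives $a\in q^{-1}\ZZ$. Let $\omega$ be the residue of
$(\beta-\alpha)/x_j^a$ for $\beta$ in the disc; it is algebraic over
$R_j=R/(x_j^{1/q})$. Take a height one prime of $R_j$ and a place of
$\operatorname{Frac}(R_j)(\omega)$ above it. Lemma~\ref{L:two}, in the
corresponding two-dimensional chart, shows that $\omega$ lies in the completed
strict henselization of $R_j$. So $\omega$ is integral over $R_j$ and generates
an extension unramified in codimension one. By purity of the branch locus,
$\omega\in R_j$. Adding a lift of $\omega x_j^a$ to $\alpha$ increases $a$, which
proves the assertion.

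Now take $b=e_1$, and let $\alpha_1\in R$ be such a center for $\DD$. Let $I_l$ be
the ideal of elements of order at least $sh_l-o(1)$ in $x_l$; we allow this
$o(1)$ to increase a bounded number of times. For $1<l\le k$, apply
Lemma~\ref{L:two} at the prime $(x_1,x_l)$, followed by the previous paragraph.
We get $\alpha_l\in R$ such that $\DD_{e_l}(\alpha_l,sh_l-o(1))$ has mass at least
$\kappa_0/2$ and $\alpha_1-\alpha_l\in I_1+I_l$.

We claim that $\alpha_i-\alpha_l\in I_i+I_l$ for $1<i<l$ as well. The same
construction, starting from $\alpha_i$, gives the center $\alpha'_l$ of a heavy
disc at $e_l$ with $\alpha_i-\alpha'_l\in I_i+I_l$. Thus
\begin{equation}\label{eq:three}
\alpha_l-\alpha'_l\in I_1+I_i+I_l.
\end{equation}
Suppose that $\alpha_l-\alpha'_l$ has leading term $\omega x_l^a$ with
$a<sh_l-\eta$. At each height one prime of $R_l$, apply Lemma~\ref{L:two} to both
discs. The resulting centers fall under Lemma~\ref{L:wall}(b). It follows that
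$\omega$ is a boundary monomial times a unit. Since $h_1,h_i\ge h_l$, its
exponents in $x_1$ and $x_i$ are less than $sh_1-\eta/2$ and $sh_i-\eta/2$. This
contradicts \eqref{eq:three}, and the claim follows.

Finally, define $\alpha\in R$ by giving each monomial outside some $I_l$ its
coefficient in $\alpha_l$, and omitting the other monomials. By the claim this is
consistent, and $\alpha\equiv\alpha_l\pmod{I_l}$ for all $l\le k$.
\end{proof}

\section{Farey models}\label{sec:farey}

We use the centers just constructed to build an orbifold model.

\subsection{Active discs}

\begin{hypothesis}\label{H:farey}
Throughout \S\ref{sec:farey}, let $\kappa$ be a small positive rational number,
and assume Hypothesis~\ref{H:level} with $S=1/\kappa$. Assume that
$F=F_0\sqcup\calH$, with the following properties.
\begin{enumerate}
\item[(a)] For $f\in F_0$, a disc at $b$ of $f$-mass at least $3\sqrt\kappa$ has
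depth at most $Sh(b)+O(\delta|b|)$.
\item[(b)] The members $f$ of $\calH$ are distinct and irreducible, with
$N_f=\deg f\le1/(2\kappa)$. The discriminant $\Delta$ of their product vanishes
only on $D'$, and $\ord_E\Delta\le Sh_E$.
\end{enumerate}
\end{hypothesis}

\begin{notation}
Put $d=\lceil4/\kappa\rceil$, $Q=d^2$, and $c=1/(10Q^2)$. We assume that $Q!$
divides $q$. Let $\Far$ be the set of nonnegative rational numbers $a$ whose
denominator $\nu(a)$ is at most $Q$. Consecutive elements $a<a'$ of $\Far$ have a
mediant $\bar a$, which satisfies
\[
5c\le\bar a-a\le\frac1{\nu(a)Q},\qquad 5c\le a'-\bar a\le\frac1{\nu(a')Q}.
\]
\end{notation}

A sharp threshold on masses would not be preserved in passing from one component
of $D'$ to another, so we average over thresholds.

\begin{defn}
Given $f\in F$, $j\le k$, and $\alpha\in\Omega$ with $e_j(\alpha)\ge0$, let
$r(\mu)$ be the largest depth in $[0,Sh_j]$ at which the disc about $\alpha$ at
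$e_j$ has $f$-mass at least $\mu$, or $0$ if there is none. A disc at $e_j$ is
\emph{active} if its depth is at most
\[
\frac1\kappa\int_\kappa^{2\kappa}r(\mu)\,d\mu
\]
for some $f$ and some $\alpha$ in it. An active disc of positive depth has mass
at least $\kappa$, and a disc of mass at least $2\kappa$ and depth at most $Sh_j$
is active. One may take $\alpha$ to be a root of $f$, so the notion depends only
on $E_j$, and not on the chart.

We call $\alpha\in R$ \emph{admissible up to time $s$} if it is a
$\kappa/4$-center up to time $s$, all of its exponents lie in $\Far$, and
$\DD_{e_l}(\alpha,sh_l-o(1))$ is active for each $l\le k$.
\end{defn}

The condition on exponents can be imposed on any $\kappa/4$-center. Delete the
monomials $x^\gamma$ with $\gamma_l\ge sh_l-o(1)$ for all $l\le k$. Each remaining
term is determined by a disc with at most $d$ conjugates. It is therefore fixed
by a subgroup of index at most $d$ in the group $\mu_q^k$ acting on $R$.

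\begin{lemma}\label{L:active}
Let $\DD$ be an active disc at $e_j$ of depth $r>0$. There exists $\alpha$,
admissible up to time $(r-o(1))/h_j$, with $e_j(\alpha-\beta)\ge r-o(1)$ for
$\beta\in\DD$.
\end{lemma}
\begin{proof}
Let $f$ and $\alpha_0$ witness that $\DD$ is active. Apply
Proposition~\ref{P:centers} to $\DD_{e_j}(\alpha_0,r(\kappa))$, obtaining a center
$\alpha$ up to time $s=(r(\kappa)-o(1))/h_j$. For the function $r(\mu)$ attached
to $\alpha$ at $e_l$, we have
\[
\int_\lambda^1\min(r(\mu),sh_l)\,d\mu
=\max_{0\le r'\le sh_l}\bigl(g_f(\alpha;e_l,r')-\lambda r'\bigr).
\]
Take $\lambda=\kappa$ and $\lambda=2\kappa$, and use \eqref{eq:linear}. The
average of $\min(r(\mu),sh_l)$ over $[\kappa,2\kappa]$ is then $th_l+o(1)$, for
some $t$ independent of $l$. For $l=j$ this average is at least $r-o(1)$.
\end{proof}

\subsection{The sequence of blowups}

\begin{defn}
A \emph{step} is a triple $(E,a,a')$, where $E$ is a component of $D'$, the
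numbers $a<a'$ are consecutive in $\Far$, and the \emph{time} $\bar a/h_E$ is at
most $S$. Order the steps by time, breaking ties arbitrarily.

Let $\DD$ be an active disc over $E$ of depth $\bar a+c$. It has at most $d$
conjugates, so it contains an element whose Puiseux expansion along $E$ has all
exponents in $\Far$. This condition is independent of coordinates, as $\Far$ is
stable under adding positive integers. Two such expansions which agree beyond
order $a$ agree to order $a'$. So $\DD$ determines a disc of depth $a'$; let
$w_\DD$ be its Gauss valuation.

Start with the affine line over the stack obtained from $Y'$ by taking $q$-th
roots of the components of $D'$. For each step in turn, blow up the ideal of
functions $g$ with $w_\DD(g)\ge a'-a$ for all such $\DD$. Let $Y_0$ be the coarse
space of the result. Let $D_0$ be the union of the preimage of $D'$ and the zero
loci of the members of $\calH$.
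\end{defn}

\begin{lemma}\label{L:blowups}
At every stage, the following hold over each closed point of $Y'$.
\begin{enumerate}
\item[(a)] The family over $R$ is nodal. At each smooth point of its closed
fibre, there is a relative coordinate $u=(y-\alpha)/x^\theta$ with $\alpha\in R$,
where each $\theta_l$ is $0$ or the upper end of a step already performed over
$E_l$. Near such a point, a step $(E_j,a,a')$ is either trivial or the blowup of
$(u,x_j^{a'-a})$ for a suitable $\alpha$; in the latter case $\theta_j=a$. Steps
are trivial near nodes.
\item[(b)] Let $\alpha$ be admissible up to time $s$, and suppose that all steps
performed have time at most $s$. Then the section $y=\alpha$ passes through a
smooth point. At this point $\theta_l\ge a'$ for every performed step
$(E_l,a,a')$ with $\bar a+2c\le sh_l$.
\item[(c)] A component created at time $s_0$ has coordinate
$(y-\alpha)/x^\theta$, where $\alpha$ is admissible up to time $s_0$ and
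$|\theta_l-s_0h_l|\le2/(\nu(\theta_l)Q)$ for all $l\le k$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction. Consider a step $(E_j,a,a')$ of time $s_0$, and one of its
discs $\DD$. By Lemma~\ref{L:active}, there is $\alpha_\DD\in\DD$ admissible up to
time $s_0$. By (b), its section passes through a smooth point $P$, with
$\theta_j=a$.

Let $\alpha$ be admissible up to time $s_0$, and suppose that it also passes
through $P$. We claim that $x_j^{a'}$ divides $\alpha-\alpha_\DD$. In case (a) of
Lemma~\ref{L:wall} this is clear, since the exponents lie in $\Far$. In case (b),
the difference is $x^\gamma$ times a unit, with $\gamma\ge\theta$ and
$\gamma\ne\theta$. If the claim fails, then $\gamma_l>\theta_l$ for some $l\ne j$
with $l\le k$. The mediant following $\theta_l$ is at most
$\gamma_l-5c\le s_0h_l-4c$. So the corresponding step has been performed, and
this contradicts (b).

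In particular, distinct discs give distinct points $P$. Near $P$, the ideal of
the step is $(u,x_j^{a'-a})$ with $u=(y-\alpha_\DD)/x^\theta$. Its blowup creates
a node $uv=x_j^{a'-a}$ and a component with coordinate $u/x_j^{a'-a}$. By the
claim, every admissible section through $P$ lifts to a smooth point of this
component. If $\alpha$ is admissible up to a time $s$ with $\bar a+2c\le sh_j$,
then $\DD_{e_j}(\alpha,\bar a+c)$ is active, and $\alpha$ can serve as
$\alpha_\DD$ for it. This proves (a) and (b).

For (c), the mediant preceding $\theta_l$, if there is one, is at most $s_0h_l$.
The mediant following $\theta_l$ is at least $s_0h_l-2c$, by (b).
\end{proof}

\subsection{Multiplicities}

\begin{prop}\label{P:orbifold}
For small $\delta$, the pair $(Y_0,D_0)$ has the following properties along the
fibre over the origin.
\begin{enumerate}
\item[(a)] It is almost toroidal, with multiplicities at most $d^{3n}$.
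\item[(b)] The log discrepancies of the components of $D_0$ are bounded in terms
of $Y'$, $D'$, $h$, and $\kappa$, independently of $F$.
\item[(c)] For $f\in F_0$, the part of $\operatorname{div}(f)$ not supported on
$D_0$ has multiplicity at most $4\sqrt\kappa\,N_f$ on the smooth cover of each
chart.
\end{enumerate}
\end{prop}
\begin{proof}
By the Abhyankar--Jung theorem, the roots of $\calH$ lie in $R$, and their
differences are units times monomials $x^\gamma$ with $\gamma_l\le Sh_l$. These
roots are admissible up to time $S$. If two of them passed through the same
point, we would have $\gamma_l>\theta_l$ for some $l$, contradicting
Lemma~\ref{L:blowups}(b). So they give disjoint sections in the smooth locus.

Let $P$ be a point of the closed fibre over $R$. Averaging over its stabilizer
in $\mu_q^k$, we may take the element $\alpha$ in the local coordinate to be
invariant. If a root of $\calH$ passes through $P$, we take that root. The chart
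of $Y_0$ is then toric in the $x_l$ and $y-\alpha$; by Artin approximation, this
formal description yields an analytic one. The rays are spanned by the
$(e_l,\theta_l)$ for $l\le k$, together with $(0,1)$ at a smooth point, or
$(e_j,a)$ at the node created by $(E_j,a,a')$, where $\theta$ refers to the new
component. Only $(0,1)$ can be free.

The stabilizer of the component created by $\DD$ has index at most $d$, as does
that of its node. The elements of this group which fix $x^\theta$ act trivially
on the component. So the primitive generator of a ray $(e_l,\theta_l)$ is
$n_l(e_l,\theta_l)$ with $n_l\le d\nu(\theta_l)\le d^3$, and similarly for
$(e_j,a)$. The lattice is contained in $\ZZ^{k+1}$, so (a) follows by taking
determinants. The corresponding divisor has log discrepancy
$n_l(A(\ord_{E_l})+\theta_l)$, where $\theta_l\le Sh_l+1$. This gives (b).

For (c), the order function on the smooth cover is the monomial valuation given
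by the sum of the primitive generators and the $(e_l,0)$ for $l>k$. Let $s_0$ be
the time at which the component was created, or $0$ for the initial component.
By Lemma~\ref{L:blowups}(c), each of these vectors $(b',r')$ other than $(0,1)$
satisfies $|r'-s_0h(b')|\le2/d$. By \eqref{eq:linear}, $g_f(\alpha;\cdot)$ is
additive on them up to an error $O(1/d)+o(1)$, with a constant depending only on
$n$. This settles the case of a node. At a smooth point, it remains to bound
\[
g_f(\alpha;b,\theta\cdot b+1)-g_f(\alpha;b,\theta\cdot b),
\qquad b=\sum_{l\le k}n_le_l+\sum_{l>k}e_l.
\]
It suffices to show that $\DD_b(\alpha,\theta\cdot b+4n/d)$ has $f$-mass less than
$3\sqrt\kappa$.

Suppose otherwise. By Hypothesis~\ref{H:farey}(a), its depth is at most
$Sh(b)+o(1)$. Proposition~\ref{P:centers} gives a $2\kappa$-center $\alpha^*$,
which we may take admissible, up to a time $s\le S$ such that both $sh(b)$ and
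$b(\alpha^*-\alpha)$ are at least $\theta\cdot b+4n/d-o(1)$. Since
$n_l\le d\nu(\theta_l)$, some $l\le k$ satisfies
$sh_l-\theta_l>3/(\nu(\theta_l)Q)$. Hence $s>s_0$, and the step beginning at
$\theta_l$ has $\bar a+2c\le sh_l$. But $b(\alpha^*-\alpha)>\theta\cdot b$, so
after all steps of time at most $s$, the section $\alpha^*$ passes through $P$.
This contradicts Lemma~\ref{L:blowups}(b).
\end{proof}

\section{Attenuation after modification}\label{sec:main}

We now complete the induction and deduce the theorem on psh functions.

\subsection{Totally bounded families}

\begin{theorem}\label{T:families}
The assertion $(P_n)$ holds for every $n\ge1$.
\end{theorem}
\begin{proof}
The case $n=1$ is trivial. Assume $(P_{n-1})$, and let a totally bounded set and
$\epsilon>0$ be given. On any fixed model, $\res_z$ is continuous for the norm.

\emph{Reduction to polynomials.}
Choose a dense sequence $v(\gotha_i)/N_i$ in the given set. For $p\ge i$, let $f$
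be a general linear combination of generators of $\gotha_i^p$, and put
$N_f=pN_i$. By Bertini's theorem on a log resolution,
$0\le v(f)-v(\gotha_i^p)\le A(v)$. So the functions $v(f)/N_f$ form a countable
totally bounded set $\calF$ whose closure contains the given set. After
rescaling, we may assume $\ord_0f\le N_f$. Choosing the $y$-axis very general, we
may assume that each $f$ is a Weierstrass polynomial of degree at most $N_f$.

Fix a small rational $\kappa>0$. Let $\calH$ be the set of irreducible
Weierstrass polynomials dividing some $f\in\calF$ with multiplicity at least
$2\kappa N_f$. Each has degree at most $1/(2\kappa)$ and divides a member of a
fixed finite $\kappa$-net, so $\calH$ is finite. Their zero loci will be part of
the boundary. We may therefore remove all factors in $\calH$ from all members of
$\calF$, which preserves total boundedness. Now each root of $f\in\calF$ has
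multiplicity less than $2\kappa N_f$.

\emph{Functions on the base.}
Write $\prod_{f'(\alpha)=0}(Z-f(\alpha+T))=\sum c_{ij}T^iZ^j$, with
$c_{ij}\in\calO_{n-1}$. For any valuation $b$ on $\calO_{n-1}$, Gauss's lemma
gives
\begin{equation}\label{eq:gauss}
N_fN_{f'}\Psi_{f,f'}(b;r,\zeta)=\min_{i,j}\bigl(b(c_{ij})+ir+jN_f\zeta\bigr).
\end{equation}
For $b$ divisorial, the Gauss valuation of a disc of depth $r>0$ about a root has
log discrepancy $A(b)+r$. Its center passes through the origin, so it extends to
$\calO_n$ with the same log discrepancy. Thus changing $f$ by $\eta$ in norm
changes $g_f$ and $\Psi_{f,f'}$ by at most $\eta(A(b)+r)$. The same estimate holds
for a change of $f'$. Indeed, for $r,\zeta\ge0$,
\[
\Psi_{f,f'}(b;r,\zeta)=\frac1{N_f}\sum_{f(\beta)=0}g_{f'}(\beta;b,r_\beta),
\]
where $r_\beta\le r$ is maximal with $g_f(\beta;b,r_\beta)\le\zeta$.

For $f\in\calF$, put
\[
\xi_f(b)=\sup_{r\ge0}\bigl(\Psi_{f,f}(b;r,r)-4\kappa r\bigr).
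\]
For $\tilde f$ in a finite $\kappa$-net of $\calF$, applying \eqref{eq:skoda} to
the discriminant of its reduced part gives
$g_{\tilde f}\le C_0A(b)+2\kappa r$. Hence
$g_f\le(C_0+\kappa)A(b)+3\kappa r$ for all $f\in\calF$. The mass of a disc is at
most $g_f/r$, so it is at most $4\kappa$ once $r\ge(C_0+\kappa)A(b)/\kappa$. The
supremum may thus be restricted to smaller $r$. It follows that the $\xi_f$ form
a totally bounded set. They are ideal functions: by \eqref{eq:gauss} and linear
programming duality, each is a finite minimum of nonnegative rational
combinations of the $b(c_{ij})$. For any $b$, a disc of $f$-mass at least
$3\sqrt\kappa$ and depth $r\ge0$ satisfies
\begin{equation}\label{eq:depth}
5\kappa r\le\xi_f(b).
\end{equation}

Put $S=1/\kappa$. Let $\calC_0$ consist of the $\xi_f$ and the function
$b(\Delta)$, where $\Delta$ is the discriminant of the product of $\calH$. Let
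$\calC$ be obtained by adding the functions
\[
b\mapsto S^{-1}\Psi_{f,f'}(b;s\xi(b),t\xi(b))
\qquad(f,f'\in\calF\cup\calH;\ \xi\in\calC_0;\ s,t\in\QQ\cap[0,S]).
\]
These are ideal functions by \eqref{eq:gauss}, and each is at most $\xi$. The
estimates above show that $\calC$ is totally bounded.

\emph{Conclusion.}
Apply Lemma~\ref{L:heights} to obtain $(Y',D')$ and $h$. In a base chart, each
member of $\calC$ has the form $\lambda h(b)+O(\delta|b|)$, and $\lambda=1$ for
some $\xi\in\calC_0$. This also holds in the two-dimensional charts, because
orders of ideals do not increase under localization. As $\Psi$ is Lipschitz in
$(r,\zeta)$, Hypothesis~\ref{H:level} follows for $r,\zeta\in[0,Sh(b)]$, and the
other cases are immediate. Hypothesis~\ref{H:farey} follows from
\eqref{eq:depth} and from $\delta<1$. Both hold for $F=F_0\sqcup\calH$, where
$F_0$ is any finite subset of $\calF$.

Take $\delta$ small in terms of $n$ and $\kappa$. Apply
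Proposition~\ref{P:orbifold}, base change to $\calO_n$, and apply
Proposition~\ref{P:resolve} with $M=12n$. We get a model $Y$ such that
$A_{Y_0}(\ord_z)=O(\kappa^{-1/4})$ at every closed point $z$, with a constant
depending only on $n$. By \eqref{eq:skoda} on the smooth covers of $Y_0$, the
members of $F_0$ have $\res_z=O(\kappa^{1/4})$. For small $\kappa$ this is at most
$\epsilon/2$.

Finally, the pair $(Y_0,D_0)$ is log canonical, so $A(v)\le K_0A_{Y_0}(v)$, where
$K_0$ is the bound in Proposition~\ref{P:orbifold}(b). Hence the boundary
components of $Y$ have log discrepancies at most some $K$ which does not depend
on $F_0$. The functionals $\res_z$ are then $2nK$-Lipschitz. We conclude by
taking $F_0$ to be an $\epsilon/(4nK)$-net of $\calF$.
\end{proof}

\subsection{Plurisubharmonic functions}

We normalize $dd^c$ so that $dd^c\log|f|=[\operatorname{div}f]$. For $u$ psh on
$(\CC^n,0)$, let $\calJ(mu)$ be the ideal of germs $f$ with $|f|e^{-mu}\in L^2$.
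For $v=\ord_E$, let $v(u)$ be the generic Lelong number along $E$ of the pullback
of $u$. Demailly's approximation theorem \cite[Proposition~3.1]{demailly} and the
change of variables formula give
\begin{equation}\label{eq:demailly}
v(\calJ(mu))\le mv(u)\le v(\calJ(mu))+A(v);
\end{equation}
see also \cite[\S5]{bfj}. In particular, \eqref{eq:skoda} also holds for psh
functions.

\begin{theorem}\label{T:main}
Let $(X,x)$ be a reduced and irreducible germ of a complex analytic space, let
$u\not\equiv-\infty$ be psh on it, and let $\epsilon>0$. After shrinking $X$, there
is a projective modification $\pi:Y\to X$, with $Y$ smooth, such that
\[
dd^c(u\circ\pi)=\sum_i\nu_i[E_i]+\Theta.
\]
Here $\sum E_i$ is a simple normal crossings divisor, the $\nu_i$ are
nonnegative, and $\Theta$ is a closed positive current whose Lelong numbers are
less than $\epsilon$ at every point of $Y$.
\end{theorem}
\begin{proof}
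Choose a finite surjective map $\rho:(X,x)\to(\CC^n,0)$, of degree $e$, and a
nonzero germ $g$ such that $\rho$ is \'etale over $g\ne0$. The sum of $u$ over the
fibres of $\rho$ extends to a psh germ $\tilde u\not\equiv-\infty$. By
\eqref{eq:demailly}, the functions $v(\calJ(m\tilde u))/m$ converge in norm to
$v(\tilde u)$. Apply Theorem~\ref{T:families} to these functions and to $v(g)$,
with a small $\epsilon'<1$. We obtain a model $(Y_1,D_1)$ such that $g$ vanishes
only on $D_1$. By Siu's decomposition, the pullback of $dd^c\tilde u$ is a divisor
supported on $D_1$ plus a closed positive current $\Theta_1$. The Lelong numbers
of $\Theta_1$ over $0$ are the limits of the numbers $\res_z$, and so are at most
$\epsilon'$.

Let $Y_0$ be the normalization of the main component of $Y_1\times_{\CC^n}X$. By
Abhyankar's lemma, it is toroidal, with simplicial cones of multiplicity at most
$e^n$. The smooth covers of its charts map to $Y_1$ by $t_i\mapsto t_i^{e_i}$,
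with $e_i\le e$. Resolve $Y_0$ by Proposition~\ref{P:resolve}, obtaining $Y$ with
boundary $\sum E_i$. For $z\in Y$ over $x$, the restriction of $\ord_z$ to $Y_1$
has log discrepancy at most a constant $C=C(n,e)$. By \eqref{eq:skoda}, the
pullback of $\Theta_1$ has Lelong number at most $C\epsilon'$ at $z$.

Define $\nu_i$ and $\Theta$ by Siu's decomposition along the $E_i$. Off the
boundary, $dd^c(u\circ\pi)$ is dominated by the pullback of $dd^c\tilde u$. Since
$\Theta$ puts no mass on the boundary, it is dominated by the pullback of
$\Theta_1$. For $\epsilon'<\epsilon/C$, its Lelong numbers are therefore less than
$\epsilon$ on $\pi^{-1}(x)$. By upper semicontinuity and properness, they remain
so over a neighborhood of $x$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adj}
D. Abramovich and A.J. de Jong, Smoothness, semistability, and toroidal geometry,
\textit{J. Algebraic Geom.} \textbf{6} (1997), 789--801.

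\bibitem{bm}
M. Blel and S.K. Mimouni, Singularit\'e et int\'egrabilit\'e des fonctions
plurisousharmoniques, \textit{Ann. Inst. Fourier} \textbf{55} (2005), 319--351.

\bibitem{borisov}
A. Borisov, On classification of toric singularities, arXiv:math/9804137.

\bibitem{bfj}
S. Boucksom, C. Favre, and M. Jonsson, Valuations and plurisubharmonic
singularities, \textit{Publ. RIMS} \textbf{44} (2008), 449--494.

\bibitem{bredon}
G.E. Bredon, \textit{Introduction to Compact Transformation Groups}, Academic
Press, 1972.

\bibitem{demailly}
J.-P. Demailly, Regularization of closed positive currents and intersection
theory, \textit{J. Algebraic Geom.} \textbf{1} (1992), 361--409.

\bibitem{dgz}
S. Dinew, V. Guedj, and A. Zeriahi, Open problems in pluripotential theory,
arXiv:1511.00705.

\bibitem{fj}
C. Favre and M. Jonsson, Valuative analysis of planar plurisubharmonic functions,
\textit{Invent. Math.} \textbf{162} (2005), 271--311.

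\bibitem{guedj}
V. Guedj, Desingularization of quasiplurisubharmonic functions,
\textit{Internat. J. Math.} \textbf{16} (2005), 555--560.

\bibitem{kedlaya}
K.S. Kedlaya, Good formal structures for flat meromorphic connections, II:
Excellent schemes, \textit{J. Amer. Math. Soc.} \textbf{24} (2011), 183--229.

\bibitem{kkms}
G. Kempf, F. Knudsen, D. Mumford, and B. Saint-Donat, \textit{Toroidal Embeddings
I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem{lawrence}
J. Lawrence, Finite unions of closed subgroups of the $n$-dimensional torus, in
\textit{Applied Geometry and Discrete Mathematics}, Amer. Math. Soc., 1991,
433--441.

\bibitem{temkin}
M. Temkin, Inseparable local uniformization, \textit{J. Algebra} \textbf{373}
(2013), 65--119.

\bibitem{vt}
M. von Thaden, Polynomial-size vectors are enough for the unimodular
triangulation of simplicial cones, arXiv:1906.09118.

\end{thebibliography}

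\end{document}
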